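\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\hh}{\mathrm{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\srk}{srk}
\DeclareMathOperator{\diam}{diam}
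\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\title[Boundary values for the cohomology of lattices]{Boundary values for the cohomology of lattices\\ and their singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a uniform lattice in a semi-simple Lie group of real rank $r$. We show that each real cohomology class of $\Gamma$ of degree $q>r$ is the Poisson integral of a cocycle on the Furstenberg boundary, with singularities bounded by a power of a logarithm. The exponent is the largest dimension of a flat whose parallel set has dimension at least $q$. In general, neither the range nor the exponent can be improved.

The main step is an estimate for integrals of arbitrary bounded forms over simplices in the symmetric space. It yields a pointwise criterion for a cohomology class to be bounded.
\end{abstract}
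\maketitle

\section{Introduction}

A closed form of degree at least two on a compact hyperbolic manifold can be integrated over ideal simplices, and the result is a bounded cocycle on the sphere at infinity. Gromov~\cite{Gromov} showed in this way that all classes of degree $q>1$ are bounded when $\Gamma$ is a uniform lattice of rank one.

Consider now a connected non-compact semi-simple Lie group $G$ with finite center, of any real rank $r$. Let $X$ be its symmetric space and $B=G/P$ its Furstenberg boundary. Monod~\cite{Monod22} proved that the continuous cohomology of $G$ admits measurable boundary values on $B$. Kupers, Rudenko and Sierra~\cite{KRS1} recently proved that all these classes are bounded, as Dupont~\cite{Dupont} had conjectured.

A lattice usually has many more classes than those coming from $G$, and they behave differently. They need not have boundary values at all~\cite[\S1]{Monod22}. If $G$ is simple, none of them is bounded in degrees below $2r$~\cite{Monod10}. This article finds what replaces Gromov's theorem for these classes.

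\medskip
We need two definitions. The \emph{parallel set} of a flat $F\subseteq X$ is the union of all flats parallel to $F$. For $q\leq \dim X$, let
$$j(q)=\max\big\{ \dim F \,:\, \dim F\leq q \text{ and the parallel set of $F$ has dimension} \geq q\big\},$$
where points count as flats. For $q\geq1$, this number is zero exactly when $q$ exceeds the \emph{splitting rank} $\srk X$, the largest dimension of a totally geodesic submanifold of the form $\RR\times Y$.

Next, a generic tuple in $B^{q+1}$ has a $G$-invariant \emph{size} $L\geq 1$, defined in Section~\ref{sec:prelim}. It becomes logarithmically large as the tuple degenerates, and it belongs to $L^p$ for all finite $p$. For $\mathrm{SL}_2(\RR)$, it is comparable to one plus the largest absolute value of the logarithm of a cross-ratio.

Fix $o\in X$ and let $\nu_x$ be the probability measure on $B$ invariant under the stabiliser of $x\in X$. A \emph{boundary value} of a class $\alpha\in \hh^q(\Gamma,\RR)$ is an integrable $\Gamma$-invariant cocycle $f$ on $B^{q+1}$ whose Poisson integral
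$$\mathscr{P}f(\gamma_0,\ldots,\gamma_q)=\int f(\xi_0,\ldots,\xi_q)\,d\nu_{\gamma_0 o}(\xi_0)\cdots d\nu_{\gamma_q o}(\xi_q)$$
represents $\alpha$.

\begin{ithm}\label{thm:main}
Let $\Gamma<G$ be a uniform lattice and let $r<q\leq\dim X$. Every class in $\hh^q(\Gamma,\RR)$ has a boundary value $f$ such that
$$|f|\ \leq\ C\, L^{j(q)}$$
for some constant $C$.
\end{ithm}

Both the range and the exponent are optimal, in every rank.

\begin{exam}\label{exam:product}
Let $\Gamma$ be a product of $r$ closed surface groups and $0\leq j\leq r$. Take the product of non-zero one-dimensional classes on $j$ of the factors with the area classes of the others. Its degree is $q=2r-j$, and $j(q)=j$. If $0<j<r$, this class has no boundary value that is $O(L^s)$ with $s<j$. If $j=r$, it has no boundary value bounded by any power of $L$. Both facts follow from Proposition~\ref{prop:sharp}.
\end{exam}

\begin{exam}
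Let $\Gamma$ be a uniform lattice in $\mathrm{Sp}_4(\RR)$, so that $r=2$ and $j(3)=1$. A non-zero holomorphic $3$-form on $\Gamma\backslash X$ defines a class which is unbounded by~\cite{Monod10}. It has a boundary value that is $O(L)$.
\end{exam}

The theorem comes from a statement about individual forms, in which no lattice appears. Say that two tangent vectors of $X$ \emph{commute} if they are proportional or span a plane of zero curvature. The \emph{Euclidean degree} $j(\omega)$ of a non-zero $q$-form $\omega$ is the largest $j$ for which there are tangent vectors $u_1,\ldots,u_q$ at some point with
$$\omega(u_1,\ldots,u_q)\neq 0, \qquad u_a \text{ commutes with } u_b \text{ for all } a\leq j,\ b\leq q.$$
Clearly $j(\omega)\leq j(q)$. In Section~\ref{sec:simplices} we attach a smooth simplex $\sigma(x_0,\ldots,x_q)$ to any points $x_i\in X$, equivariantly and compatibly with faces.

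\begin{ithm}\label{thm:forms}
Let $\omega$ be a bounded smooth $q$-form on $X$, with $q\geq 1$.
\begin{enumerate}[(i)]
\item There is a constant $C$, depending only on $G$, such that
$$\int_{\sigma(x_0,\ldots,x_q)}|\omega|\ \leq\ C\,\|\omega\|_\infty\,\big(1+\diam\{x_0,\ldots,x_q\}\big)^{j(\omega)}.$$
\item Suppose that $\omega$ is closed and invariant under a discrete group $\Gamma<G$. If $q>r$ or $j(\omega)=0$, then its class in $\hh^q(\Gamma,\RR)$ has a boundary value that is $O(L^{j(\omega)})$.
\end{enumerate}
\end{ithm}

In particular, the pointwise condition $j(\omega)=0$ implies that the class of $\omega$ is bounded. When $X$ is Hermitian, let $s(X)$ be the largest dimension of the complex span of a tangent space to the parallel set of a geodesic.

\begin{icor}\label{cor:bounded}
Let $\Gamma<G$ be discrete and let $\omega$ be a bounded closed $\Gamma$-invariant $q$-form on $X$. The class of $\omega$ is bounded in each of the following cases:
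\begin{enumerate}[(i)]
\item $X$ is Hermitian and $\omega$ has type $(a,b)$ with $\max(a,b)>s(X)$;
\item $q>\srk X$;
\item $\omega$ is $G$-invariant.
\end{enumerate}
\end{icor}

\begin{exam}
Let $G=\mathrm{SU}(m,n)$ with $3\leq m<n$, and view tangent vectors as complex $m\times n$ matrices. By the singular value decomposition, the centraliser of a matrix of rank $k\geq1$ lies in the sum of the Hermitian $k\times k$ matrices and of a complementary $(m-k)\times(n-k)$ block. Hence
$$s(X)\leq\max\big(m^2,\ 1+(m-1)(n-1)\big)<mn<1+2(m-1)(n-1)\leq\srk X.$$
So, on any compact quotient of $X$, all holomorphic forms of top degree $mn$ define bounded classes. For large $m$, this degree is only about half the splitting rank.
\end{exam}

\begin{rem}
If $G$ is simple and $\Gamma$ is a uniform lattice, all classes of degree below $r$ come from $G$~\cite[Ch.~VII]{Borel-Wallach}. Therefore the whole cohomology of $\Gamma$ has boundary values with logarithmic singularities, except possibly in the single degree $r$.
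\end{rem}

\begin{rem}
We do not determine the image of the bounded cohomology of a given lattice between the degrees $2r$ and $\srk X$. The condition $j(\omega)=0$ is only shown to be sufficient, and a particular class may have a smaller exponent than the one provided here.
\end{rem}

\medskip
\noindent
\textbf{On previous work.}
Simplices defined by barycentres were introduced by Lafont and Schmidt~\cite{LS}, following Besson--Courtois--Gallot~\cite{BCG} and Connell--Farb~\cite{CF}. They proved that the volume class is bounded; the case of $\mathrm{SL}_3(\RR)$ is due to Bucher~\cite{Bucher}. Lafont--Wang~\cite{LW} extended the method to lower degrees. Wang~\cite{Wang} introduced the splitting rank and reached all degrees $q\geq \srk X+2$, when $X$ avoids a few small factors. Corollary~\ref{cor:bounded}(ii) adds the last possible degree and removes the exceptions. Corollary~\ref{cor:bounded}(iii) is not new: it is the theorem of~\cite{KRS1}, which appears here as a special case of the criterion. The corresponding injectivity statement for $G$ is false~\cite{KRS2}.

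The barycentre arguments just cited bound a Jacobian pointwise. We allow it to be large, and show that this happens only in thin slabs of the parameter simplex. For this purpose we use convex functions of Kempf--Ness type~\cite{KN}, whose slopes along nearly flat directions are close to a finite set of weights. The passage to the boundary follows the pattern of~\cite{Monod22}, where one, two and at least three points at infinity are treated separately.

\section{Notation and preliminaries}\label{sec:prelim}

Write $\fg=\fk\oplus\fp$ for the Cartan decomposition at $o$, so that $T_oX=\fp$. Two vectors of $\fp$ commute in the above sense exactly when their bracket is zero. Let $\fa\subseteq\fp$ be maximal abelian, let $P=MAN$ be a corresponding minimal parabolic, and let $2\rho$ be the sum of the positive roots with multiplicities. We use the Killing metric on $X$, and the inner product on $\fg$ given by the Killing form and the Cartan involution $\theta$. Transposition is then $Y^{\top}=-\theta Y$.

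The symbols $\lesssim$, $\asymp$ and the letter $C$ refer to constants depending only on $G$; the degree $q$ is at most $\dim X$ throughout. Cochains are homogeneous. The formula for the Poisson kernel gives $\kappa>0$ with
\begin{equation}\label{eq:poisson}
\nu_x\ \leq\ e^{\kappa\, d(x,y)}\,\nu_y \qquad (x,y\in X).
\end{equation}

Let $\xi^+\in B$ be the point fixed by $P$ and $\xi^-$ the opposite point fixed by $MA$. Almost every pair in $B^2$ has the form $(g\xi^+,g\xi^-)$. It determines the maximal flat $F(g\xi^+,g\xi^-)=gAo$, which does not depend on the order of the two points.

Almost every point of $B$ is $n\xi^-$ for a unique $n=\exp\big(\sum_\alpha Y_\alpha\big)$ in $N$, with $Y_\alpha\neq0$ for all simple roots $\alpha$. Define $a(n)\in A$ by requiring $\alpha(\log a(n))=\log\|Y_\alpha\|$ for simple $\alpha$. Conjugating $n$ by $ma\in MA$ multiplies $a(n)$ by $a$. Hence
$$z(g\xi^+,g\xi^-,gn\xi^-)=g\,a(n)\,o$$
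is a well-defined equivariant \emph{centre} for generic triples. For a generic tuple $\xi=(\xi_1,\ldots,\xi_k)$, set
$$\ell_x(\xi)=1+\sum_{a<b}d\big(x,F(\xi_a,\xi_b)\big)+\sum_{a<b<c}d\big(x,z(\xi_a,\xi_b,\xi_c)\big),\qquad L(\xi)=\inf_{x\in X}\ell_x(\xi).$$

\begin{lem}\label{lem:moments}
For each $k$ there is $\epsilon>0$ such that $\exp(\epsilon\,\ell_o)$ is $\nu_o^{\otimes k}$-integrable.
\end{lem}

\begin{proof}
For $\zeta=n\xi^-$, the flat $F(\xi^+,\zeta)$ contains $no$. Thus
$$d\big(o,F(\xi^+,\zeta)\big)+d\big(o,z(\xi^+,\xi^-,\zeta)\big)\ \lesssim\ \log\big(2+\|\log n\|^2\big)+\sum_{\alpha\text{ simple}}\big|\log\|Y_\alpha\|^2\big|.$$
The arguments of these logarithms are non-zero rational functions on the real projective variety $B$. Each is therefore a quotient of two non-zero real analytic functions on $B$. A small negative power of such an analytic function is integrable, so the left hand side has an exponential tail under $\nu_o$.

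The stabiliser of $o$ is transitive on $B$, so this settles the terms of $\ell_o$ given by pairs. For a triple $(\xi,\eta,\zeta)$, let $y$ be the point of $F(\xi,\eta)$ nearest to $o$ and let $D=d(o,y)$. Some element of $G$ sends $(\xi^+,\xi^-,o)$ to $(\xi,\eta,y)$. By~\eqref{eq:poisson}, the set of $\zeta$ with $d(y,z(\xi,\eta,\zeta))>s$ has $\nu_o$-measure at most $Ce^{\kappa D-\epsilon' s}$, for some $\epsilon'>0$. Distinguishing whether or not $\kappa D\leq\epsilon' s/2$, we find an exponential tail for $d(o,z(\xi,\eta,\zeta))$ as well.
\end{proof}

Finally we recall the prism operators on chains of tuples. Given maps $f_0,f_1\colon X\to X$, the operator
$$\Pi(f_0,f_1)(y_0,\ldots,y_p)=\sum_{i=0}^p(-1)^i(f_0y_0,\ldots,f_0y_i,f_1y_i,\ldots,f_1y_p)$$
satisfies $\partial\Pi+\Pi\partial=f_1-f_0$. The standard triangulation of $\Delta^2\times\Delta^p$ gives likewise an operator $\mathsf D=\Pi(f_0,f_1,f_2)$ of degree two with
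\begin{equation}\label{eq:prism}
\partial \mathsf D-\mathsf D\partial=\Pi(f_1,f_2)-\Pi(f_0,f_2)+\Pi(f_0,f_1).
\end{equation}
It produces a bounded number of simplices, all with vertices among the $f_ay_i$.

\section{Simplices in the symmetric space}\label{sec:simplices}

Let $V=\wedge^{\dim\fn}\fg$ with its natural inner product. Elements of $\fp$ act on $V$ by symmetric traceless operators. The weight $2\rho$ has a one-dimensional weight space, spanned by a unit vector $v_+$ which is killed by $\fn$. For $H$ in the closed positive chamber, $2\rho(H)$ is the largest eigenvalue of $H$ on $V$.

For $p=go$ and $x=ho$, let $\phi_p(x)$ be the logarithm of the Hilbert--Schmidt norm of $g\inv h$ on $V$. The Cartan decomposition shows that $d(p,x)\lesssim\phi_p(x)\lesssim 1+d(p,x)$.

If $p=\exp(y)o$ with $y\in\fp$, put $\varrho=e^{-2y}/\tr e^{-2y}$. This is a positive definite operator of trace one on $V$. For $u\in\fp$ we have
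$$\phi_p(\exp(su)o)=\tfrac12\log\tr(\varrho\, e^{2su})+\text{constant}.$$
Hence the first two derivatives of $\phi_p$ at $o$ are a mean and twice a variance:
\begin{equation}\label{eq:variance}
d\phi_p(u)=\tr(\varrho u),\qquad \nabla^2\phi_p(u,u)=2\big(\tr(\varrho u^2)-\tr(\varrho u)^2\big).
\end{equation}
The eigenvalues of $\varrho$ are at least $e^{-C(1+d(p,o))}$. So $\phi_p$ is strictly convex, with a Hessian bounded below by a quantity of this form.

Given $x_0,\ldots,x_q\in X$ and non-negative weights $t=(t_0,\ldots,t_q)\neq0$, let $\sigma(t)$ be the unique minimum of $\sum t_i\phi_{x_i}$. It only depends on the ratios of the $t_i$. This defines a smooth simplex $\sigma=\sigma(x_0,\ldots,x_q)$, equivariantly and compatibly with faces.

Write $R$ for the diameter of the set of vertices. Then $d(\sigma(t),x_i)\lesssim 1+R$. Consequently, if $\max t_i=1$, the Hessian of $\sum t_i\phi_{x_i}$ at $\sigma(t)$ is at least
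\begin{equation}\label{eq:tau}
\tau=e^{-C(1+R)}.
\end{equation}

\begin{lem}\label{lem:flat}
Let $q>r$ and $0\leq\epsilon\leq1$. If all vertices are within distance $\epsilon$ of a maximal flat, then the $q$-volume of $\sigma$ is at most $\epsilon\, e^{C(1+R)}$.
\end{lem}

\begin{proof}
If $p\in Ao$, then $\varrho$ preserves the weight spaces of $V$, so $d\phi_p$ vanishes on the orthogonal of $\fa$ at $o$. It follows that a simplex with vertices in a maximal flat lies in that flat. Its $q$-dimensional Jacobian is then zero.

The derivatives of order at most three of $(p,x)\mapsto\phi_p(x)$ are bounded by $e^{C(1+d(p,x))}$. By~\eqref{eq:tau} and the implicit function theorem, the Jacobian of $\sigma$ at $t$ is a Lipschitz function of the vertices, with constant $e^{C(1+R)}$. It remains to move the vertices onto the flat.
\end{proof}

We now describe the derivative of $\sigma$ much more precisely. Up to reordering, we may work on the part of the simplex where $t_0$ is the largest weight. There we use the coordinates
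$$t_0=1,\qquad (t_1,\ldots,t_q)\in(0,1]^q.$$
Fix an orthonormal basis $(u_b)$ of the orthogonal of $\fa$ in $\fp$, of the form $u_b=Y_b+Y_b^\top$ with $Y_b$ in the root space of a positive root $\alpha_b$. We call these $b$ the \emph{root indices}. The basis will be completed by vectors $u_1,\ldots,u_r\in\fa$, and $1,\ldots,r$ are the \emph{flat indices}. Note that $u_b$ commutes with $u_l$ if and only if $\alpha_b(u_l)=0$.

\begin{prop}\label{prop:frame}
Fix $t$. After translating the simplex by a suitable element of $G$, we have $\sigma(t)=o$ and there are
\begin{itemize}
\item a basis $u_1,\ldots,u_r$ of $\fa$, taken from a finite list depending only on $G$,
\item weights $\mu_0,\ldots,\mu_q$ of $V$,
\item numbers $\tau\lesssim w_1\leq\cdots\leq w_r\lesssim1$,
\end{itemize}
with the following properties. For a root index $b$, put $w_b=\min\{w_l:\alpha_b(u_l)\neq0\}$.
\begin{enumerate}[(i)]
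\item For every flat index $l$ we have $\big|\sum_{i=0}^q t_i\,\mu_i(u_l)\big|\lesssim w_l$.
\item We have $\partial\sigma/\partial t_i=\sum_{a,b}N_{ab}\,h_{bi}\,u_a$ for matrices $N$ and $h$ satisfying
$$|N_{ab}|\lesssim\sqrt{\min(w_a,w_b)}\quad\text{($a$ root)},\qquad |N_{ab}|\lesssim\sqrt{\min(w_a,w_b)/w_a}\quad\text{($a$ flat)},$$
$$|h_{bi}|\lesssim t_i^{-1/2}\quad\text{($b$ root)},\qquad \Big|h_{li}-\frac{\mu_i(u_l)}{w_l}\Big|\lesssim\frac1{\max(t_i,w_l)}\quad\text{($l$ flat)}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Translate so that $\sigma(t)=o$ and $x_0=\exp(-H)o$ with $H$ in the closed positive chamber. Let $\varrho_i$ be the operator attached to $x_i$, and write
$$m_i(u)=\tr(\varrho_iu),\qquad \Cov_i(u,u')=\tr(\varrho_iuu')-m_i(u)m_i(u'),\qquad Q=\sum_{i=0}^q t_i\Cov_i.$$
Put $\Var_i(u)=\Cov_i(u,u)$. By~\eqref{eq:variance}, the equation defining $\sigma(t)$ and its derivative read
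\begin{equation}\label{eq:critical}
\sum_{i=0}^q t_im_i=0,\qquad 2\,Q\big(\partial\sigma/\partial t_i,\ \cdot\ \big)=-m_i.
\end{equation}

\smallskip
\emph{Step 1: the form $Q$ on $\fa$.} Let $\pi_i(\mu)$ be the trace of $\varrho_i$ against the projection onto the weight space of $\mu$; it is zero if $\mu$ is not a weight. Choose $\mu_i$ maximising $\pi_i$, so that $\pi_i(\mu_i)\gtrsim1$. For $u\in\fa$,
$$\Var_i(u)=\tfrac12\sum_{\mu,\mu'}\pi_i(\mu)\pi_i(\mu')\,(\mu-\mu')(u)^2\ \asymp\ \sum_\mu\pi_i(\mu)\,(\mu-\mu_i)(u)^2.$$
Let $\beta$ range over the finite set of non-zero differences of weights, and put $k(\beta)=\sum_it_i\pi_i(\mu_i+\beta)$. Then $Q(u,u)\asymp\sum_\beta k(\beta)\beta(u)^2$ on $\fa$.

Choose $\beta_r,\beta_{r-1},\ldots,\beta_1$ in this order, each maximising $k$ among the $\beta$ that are linearly independent of those already chosen. Let $w_l=k(\beta_l)$ and let $(u_l)$ be the basis dual to $(\beta_l)$. If $k(\beta)>w_l$, then $\beta$ is in the span of $\beta_{l+1},\ldots,\beta_r$. In other words,
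\begin{equation}\label{eq:greedy}
\beta(u_l)\neq0\ \Longrightarrow\ k(\beta)\leq w_l.
\end{equation}
It follows that $Q(u,u)\asymp\sum_l w_l\beta_l(u)^2$ on $\fa$. In particular $w_1\gtrsim\tau$.

\smallskip
\emph{Step 2: the form $Q$ on $\fp$.} Write $u=u'+u''$ with $u'\in\fa$ and $u''=\sum_{\alpha>0}(Y_\alpha+Y_\alpha^\top)$. The vector $v_+$ is an eigenvector of $\varrho_0$ for its largest eigenvalue, which is at least $1/\dim V$. Therefore
$$Q(u,u)\ \geq\ \Var_0(u)\ \gtrsim\ \big\|(u-m_0(u))v_+\big\|^2\ \geq\ \sum_{\alpha>0}\|Y_\alpha^\top v_+\|^2.$$
Since $Y_\alpha v_+=0$, we have $\|Y_\alpha^\top v_+\|^2=2\rho([Y_\alpha,Y_\alpha^\top])=2\langle\rho,\alpha\rangle\|Y_\alpha\|^2$. Thus $Q(u,u)\gtrsim\|u''\|^2$. As $Q$ is also bounded above, the triangle inequality for $\sqrt Q$ gives $Q(u,u)\asymp Q(u',u')+\|u''\|^2$.

Put $D_a=\sqrt{w_a}$ for flat indices and $D_a=1$ for root indices. We have shown that the symmetric matrix
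$$S_{ab}=Q(u_a,u_b)/(D_aD_b)$$
has all its eigenvalues bounded above and below by positive constants.

\smallskip
\emph{Step 3: concentration.} Let $E_{il}$ be the projection onto the eigenspace of $u_l$ in $V$ with eigenvalue $\mu_i(u_l)$, and let $\varepsilon_{il}=\tr(\varrho_i(1-E_{il}))$. By~\eqref{eq:greedy},
\begin{equation}\label{eq:eps}
\varepsilon_{il}\ \lesssim\ \min(1,\,w_l/t_i).
\end{equation}
Let $T$ be an operator on $V$ with $\|T\|\lesssim1$. The Cauchy--Schwarz inequality for $\varrho_i$ gives
\begin{equation}\label{eq:CS}
|\tr\varrho_iT|\lesssim\varepsilon_{il}\ \text{ if } E_{il}T=TE_{il}=0,\qquad |\tr\varrho_iT|\lesssim\sqrt{\varepsilon_{il}}\ \text{ if } E_{il}TE_{il}=0.
\end{equation}
The first case applies to $T=u_l-\mu_i(u_l)$, so that
\begin{equation}\label{eq:mean}
|m_i(u_l)-\mu_i(u_l)|\lesssim\varepsilon_{il}.
\end{equation}
Together with~\eqref{eq:critical} and~\eqref{eq:eps}, this proves~(i). The second case applies to $T=u_b$ whenever $\alpha_b(u_l)\neq0$. Choosing such an $l$ with $w_l=w_b$, we get
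\begin{equation}\label{eq:rootmean}
|m_i(u_b)|\lesssim\sqrt{w_b/t_i}\qquad\text{for every root index } b.
\end{equation}

\smallskip
\emph{Step 4: the inverse of $S$.} We claim that
\begin{equation}\label{eq:decay}
|S_{ab}|\lesssim\sqrt{w_a/w_b}\qquad\text{for all } a,b.
\end{equation}
We may assume $w_a<w_b$. If $a$ is flat, let $l=a$. Otherwise choose a flat index $l$ with $w_l=w_a$ and $\alpha_a(u_l)\neq0$. In both cases $u_b$ commutes with $u_l$, because $w_b>w_l$.

If $a$ is flat, the first case of~\eqref{eq:CS} applies to $(u_l-\mu_i(u_l))u_b$. With~\eqref{eq:mean} it gives $|\Cov_i(u_a,u_b)|\lesssim\varepsilon_{il}$, hence $|Q(u_a,u_b)|\lesssim w_a$. If $a$ is a root index, the second case applies to $u_a$ and to $u_au_b$. It gives $|\Cov_i(u_a,u_b)|\lesssim\sqrt{\varepsilon_{il}}$, hence $|Q(u_a,u_b)|\lesssim\sqrt{w_a}$. Either way $|Q(u_a,u_b)|\lesssim D_a\sqrt{w_a}$. Since $D_b\gtrsim\sqrt{w_b}$, the claim follows.

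Let $W$ be the diagonal matrix with entries $\sqrt{w_a}$. By~\eqref{eq:decay}, the matrix $W\inv SW$ has bounded entries, and its determinant is $\det S\asymp1$. By Cramer's rule its inverse has bounded entries. As $S\inv$ is symmetric, we conclude that
$$|(S\inv)_{ab}|\ \lesssim\ \sqrt{\min(w_a,w_b)/\max(w_a,w_b)}.$$
Now set
$$h_{bi}=\frac{m_i(u_b)}{D_b\sqrt{w_b}},\qquad N_{ab}=-\frac{\sqrt{w_b}}{2D_a}\,(S\inv)_{ab}.$$
The formula in~(ii) is~\eqref{eq:critical}. The bounds on $N$ follow from the last estimate, and those on $h$ from~\eqref{eq:eps}, \eqref{eq:mean} and~\eqref{eq:rootmean}.
\end{proof}

\section{Integrals over simplices}

\begin{proof}[Proof of Theorem~\ref{thm:forms}(i)]
Assume $\|\omega\|_\infty=1$ and put $j=j(\omega)$. It suffices to bound the integral over the cube $(0,1]^q$ considered above. Fix $t$ and use the notation of Proposition~\ref{prop:frame}. By the Cauchy--Binet formula, the density of $\sigma^*\omega$ at $t$ is
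$$\sum_{I,J}\omega_I\,\det(N_{IJ})\,\det(h_J).$$
Here $I$ and $J$ range over sets of $q$ indices, $\omega_I$ is the value of $\omega$ on the vectors $u_a$ with $a\in I$, and $h_J$ consists of the rows of $h$ indexed by $J$. All $\omega_I$ and $N_{ab}$ are bounded. Among the flat indices in $J$, call the $j$ smallest ones \emph{low} and the remaining ones, if any, \emph{high}.

\smallskip
\emph{The high indices come with a gain.} We claim that if $\omega_I\neq0$, then
\begin{equation}\label{eq:gain}
|\det N_{IJ}|\ \lesssim\ \prod_{l\in J\text{ high}}w_l^{\delta},\qquad\text{where }\delta=\frac1{2r}.
\end{equation}
We may assume that there are high indices. Let $l_0<\cdots<l_j$ be the smallest flat indices in $J$. Every high $l$ satisfies $w_l\geq w_{l_j}$, so it is enough to bound each term of the determinant by $C\sqrt{w_{l_j}}$. Such a term is given by a bijection between $I$ and $J$. Let $a_s\in I$ be the index matched with $l_s$.

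If some $a_s$ is a root index, then $|N_{a_sl_s}|\lesssim\sqrt{w_{l_s}}\leq\sqrt{w_{l_j}}$ and we are done. Otherwise $a_0,\ldots,a_j$ are $j+1$ flat indices. By the definition of $j(\omega)$, one of the vectors $u_{a_s}$ fails to commute with some $u_b$ with $b\in I$. This $b$ is a root index and $w_b\leq w_{a_s}$. The factor in row $b$ is thus $\lesssim\sqrt{w_{a_s}}$, and the factor in row $a_s$ is $\lesssim\sqrt{w_{l_s}/w_{a_s}}$. Their product is $\lesssim\sqrt{w_{l_s}}$, which proves~\eqref{eq:gain}.

\smallskip
\emph{Expanding $\det h_J$.} Split each flat row of $h_J$ into its main part $\mu_i(u_l)/w_l$ and an error. We obtain a bounded number of determinants, according to the set $\Lambda$ of flat rows for which the main part is taken. Expand each of them along the rows in $\Lambda$, and expand the complementary minor completely. Every resulting term is a product of
$$\det\big(\mu_i(u_l)\big)_{l\in\Lambda,\ i\in T}\ \prod_{l\in\Lambda}w_l\inv,\qquad\text{for some } T\subseteq\{1,\ldots,q\}\text{ with }|T|=|\Lambda|,$$
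and of one entry in each column $i\notin T$. We may assume that the determinant displayed here is non-zero. It takes only finitely many values.

Attach each factor $w_l^\delta$ of~\eqref{eq:gain} to its row. The entry in a column $i\notin T$ is then $\lesssim\psi_i(t_i)$, where
$$\psi_i(s)=\begin{cases} s^{-1/2}&\text{in a root row,}\\ s^{\delta-1}&\text{in a high row,}\\ 1/\max(s,\tau)&\text{in a low row.}\end{cases}$$
For high rows we used $w^\delta/\max(s,w)\leq s^{\delta-1}$. The integral of $\psi_i$ over $(0,1]$ is bounded in the first two cases and is $\lesssim1+R$ in the third.

\smallskip
\emph{The slabs.} For $l\in\Lambda$, let $n_l$ be the integer with $2^{-n_l-1}<w_l\leq2^{-n_l}$. Thus $-C\leq n_l\leq C(1+R)$. By Proposition~\ref{prop:frame}(i), the point $t$ lies in the set
$$Z_n=\Big\{t\ :\ \Big|\sum_{i=0}^qt_i\,\mu_i(u_l)\Big|\leq C\,2^{-n_l}\ \text{ for all } l\in\Lambda\Big\}.$$
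The term under consideration is therefore bounded at $t$ by a constant times
\begin{equation}\label{eq:majorant}
\sum_n\ \mathbf 1_{Z_n}(t)\ \prod_{l\in\Lambda}2^{n_l}\prod_{l\in\Lambda\text{ high}}2^{-\delta n_l}\ \prod_{i\notin T}\psi_i(t_i),
\end{equation}
where each $n_l$ runs over the above range.

The function~\eqref{eq:majorant} is determined by $R$ and by discrete data: the basis $(u_l)$, the weights $\mu_i$, and the choices made in the expansions. These data vary with $t$, but within a fixed finite set. So the density of $\sigma^*\omega$ is bounded on the whole cube by a constant times the sum of boundedly many functions~\eqref{eq:majorant}.

It remains to integrate one of them. Fix the $t_i$ with $i\notin T$. The matrix $(\mu_i(u_l))_{l\in\Lambda,\,i\in T}$ is invertible, so the corresponding slice of $Z_n$ has measure $\lesssim\prod_{l\in\Lambda}2^{-n_l}$. This cancels the first product in~\eqref{eq:majorant}. The sum over $n_l$ is then bounded if $l$ is high and $\lesssim1+R$ if $l$ is low. Altogether each low index contributes a factor $1+R$, and nothing else does. There are at most $j$ low indices.
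\end{proof}

If $\omega$ is closed, Stokes' theorem shows that
$$c(x_0,\ldots,x_q)=\int_{\sigma(x_0,\ldots,x_q)}\omega$$
is a cocycle on $X^{q+1}$. If moreover $\omega$ is invariant under a discrete group $\Gamma$, the restriction of $c$ to the orbit $\Gamma o$ represents the class of $\omega$.

\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
We show that $j(\omega)=0$ in each case; complex forms are split into real and imaginary parts. Let $e\in\fp$ be non-zero and let $\fp^e$ be its centraliser in $\fp$, which is the tangent space to the parallel set of the geodesic of $e$. We need $\iota_e\omega$ to vanish on $\fp^e$.

In case~(ii), $\omega$ vanishes on $\fp^e$ because $\dim\fp^e<q$. In case~(i), it vanishes on the complex span of $\fp^e$ because of its type.

In case~(iii), view $\omega$ as an invariant closed form on the compact dual $X_U$, where $U$ is the simply connected compact group with Lie algebra $\mathfrak u=\fk\oplus i\fp$. For Killing fields $y,y'$ we have $\iota_{[y,y']}\omega=\pm\, d\,\iota_y\iota_{y'}\omega$. Since $\mathfrak u=[\mathfrak u,\mathfrak u]$, the contraction $\eta$ of $\omega$ with the Killing field of $ie$ is exact.

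Let $U^e$ be the identity component of the centraliser of $ie$ in $U$. Its orbit through the base point is a compact symmetric space with tangent space $i\fp^e$. On this orbit $\eta$ is $U^e$-invariant and exact, so by averaging it has an invariant primitive. But invariant forms on a symmetric space are closed. Hence $\eta$ vanishes on the orbit.
\end{proof}

\section{One point at infinity}

In this section $\omega$ is closed, $\|\omega\|_\infty\leq 1$ and $q>r$. We assume that $j=j(\omega)\geq1$, and $c$ is the cocycle defined above.

\begin{prop}\label{prop:one}
There is a Borel family of cochains $\beta_\xi\colon X^q\to\RR$, indexed by $\xi\in B$ and depending $G$-equivariantly on $(\omega,\xi)$, such that:
\begin{enumerate}[(i)]
\item $d\beta_\xi=c$;
\item $|\beta_\xi(y)|\lesssim(1+\diam y)^j$ for all $y\in X^q$;
\item $\beta_\xi(y)=0$ if $y$ is contained in a flat $F(\xi,\eta)$.
\end{enumerate}
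\end{prop}

\begin{proof}
Fix a unit vector $Z$ in the open positive chamber and let $\lambda>0$ be the least value of a positive root on $Z$. For $\xi=g\xi^+$, define a flow on $X=gNAo$ by
$$\varphi_s(gnao)=gna\exp(sZ)\,o\qquad(s\geq0).$$
It does not depend on the choice of $g$, and it preserves every flat $F(\xi,\eta)$. In the left invariant frame of $NA$, its derivative is $\mathrm{Ad}\exp(-sZ)$. Thus $\varphi_s$ is $1$-Lipschitz and contracts the $N$-orbits by $e^{-\lambda s}$. If $y$ has diameter $R$, it follows that the points $\varphi_sy_i$ are within $e^{C(1+R)-\lambda s}$ of a maximal flat which does not depend on $s$.

Let $T_n=(1+\vartheta)^n$ for $n\geq 0$, where $\vartheta>0$ is small. Define
$$\mathsf L_n=\Pi(\id,\varphi_{T_n}),\qquad\mathsf S_n=\Pi(\varphi_{T_n},\varphi_{T_{n+1}}),\qquad\mathsf D_n=\Pi(\id,\varphi_{T_n},\varphi_{T_{n+1}}).$$
For a tuple $y$ of diameter $R$, let $n(y)$ be the least $n$ with $T_n\geq C_1(1+R)$, where $C_1$ is large. The simplices of $\mathsf S_ny$ have diameter at most $R+\vartheta T_n$. By Lemma~\ref{lem:flat}, we can choose $\vartheta$ and $C_1$, depending only on $G$, such that
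\begin{equation}\label{eq:tail}
|c(\mathsf S_ny)|\lesssim e^{-\lambda T_n/4}\qquad\text{for } n\geq n(y).
\end{equation}
The same lemma shows that $\varphi_s^*c$ tends to zero pointwise as $s\to\infty$. Therefore
$$\beta^0(y)=-c(\mathsf L_0y)-\sum_{n\geq0}c(\mathsf S_ny)$$
converges and satisfies $d\beta^0=c$.

Estimating this series term by term would lose a factor $\log R$, so we correct it by a coboundary. For $y'\in X^{q-1}$, put
$$v(y')=\sum_{n<n(y')}c(\mathsf D_ny'),\qquad\text{and define}\qquad\beta_\xi=\beta^0-dv.$$
Then~(i) holds. So does~(iii), since in that case every simplex involved lies in a flat of dimension $r<q$.

To prove~(ii), let $m=n(y)$. Summing~\eqref{eq:prism} gives
$$\mathsf L_0+\sum_{n<m}\mathsf S_n=\mathsf L_m+\sum_{n<m}(\partial\mathsf D_n-\mathsf D_n\partial).$$
Write $\partial y=\sum_i(-1)^iy^{(i)}$ and note that $n(y^{(i)})\leq m$. Since $c$ is a cocycle, we obtain
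$$\beta_\xi(y)=-c(\mathsf L_my)-\sum_{n\geq m}c(\mathsf S_ny)+\sum_i(-1)^i\sum_{n(y^{(i)})\leq n<m}c\big(\mathsf D_ny^{(i)}\big).$$
By Theorem~\ref{thm:forms}(i), the first term is $\lesssim T_m^j$. The second is bounded, by~\eqref{eq:tail}. In the third, the simplices of $\mathsf D_ny^{(i)}$ have diameter $\lesssim T_n$, so they contribute $\lesssim T_n^j$. As $j\geq1$, this geometric sum is $\lesssim T_m^j$. Finally $T_m\asymp1+R$.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:forms}(ii)]
Suppose first that $j(\omega)=0$. Then the class of $\omega$ is bounded. The Poisson integral identifies the cohomology of the complex $L^\infty(B^{\bullet+1})^\Gamma$ with the bounded cohomology of $\Gamma$, because the action on $B$ is amenable; see~\cite{BM} or~\cite[\S7.5]{Monod01}. This gives a bounded boundary value.

Suppose now that $j=j(\omega)\geq1$ and $q>r$. We consider functions of several points of $X$ and of a generic tuple in $B$. Write $d$ and $\delta$ for the homogeneous differentials in these two sets of variables; they commute. We construct $\Gamma$-invariant Borel functions $b_k$ on $B^k\times X^{q-k+1}$, for $0\leq k\leq q$, such that
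$$b_0=c,\qquad db_k=\delta b_{k-1}.$$
At each stage $\delta b_{k-1}$ is $d$-closed, so we only need a primitive for it.

For one point, take $b_1(\xi)=\beta_\xi$. For two points, let $\pr$ be the nearest point projection onto $F(\xi,\eta)$. By Proposition~\ref{prop:one}(iii), the cocycle $\delta b_1(\xi,\eta)=\beta_\eta-\beta_\xi$ vanishes on tuples in this flat. Hence we can take
$$b_2(\xi,\eta)=(\beta_\eta-\beta_\xi)\circ\Pi(\pr,\id).$$
For $k\geq3$ points, we take a cone with apex at a centre:
$$b_k(\xi_1,\ldots,\xi_k)(y)=\delta b_{k-1}(\xi_1,\ldots,\xi_k)\big(z(\xi_1,\xi_2,\xi_3),\,y\big).$$

The function $f=\delta b_q$ on $B^{q+1}\times X$ is $d$-closed, which means that it does not depend on the point $x\in X$. It is thus a $\Gamma$-invariant cocycle on $B^{q+1}$. Unwinding the definitions at any given $x$, we see that $f(\xi)$ is a signed sum of boundedly many values $\beta_{\xi_i}(y)$. Each entry of $y$ is $x$, or a centre $z(\xi_a,\xi_b,\xi_c)$, or the projection of such a point onto a flat $F(\xi_a,\xi_b)$. All these points are at distance $\lesssim\ell_x(\xi)$ from $x$. Proposition~\ref{prop:one}(ii) now gives $|f|\lesssim\|\omega\|_\infty\,\ell_x^j$ for every $x$, and hence $|f|\lesssim\|\omega\|_\infty L^j$.

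It remains to identify $\mathscr Pf$. For fixed points in $X$, the same argument bounds each $b_k$ by a multiple of $\ell_o^j$. By Lemma~\ref{lem:moments}, we can therefore define $\Gamma$-invariant cochains
\begin{align*}
c_k(x_0,\ldots,x_q)&=\int\delta b_k(\xi_0,\ldots,\xi_k)(x_k,\ldots,x_q)\,\prod_{i\leq k}d\nu_{x_i}(\xi_i),\\
g_k(x_0,\ldots,x_{q-1})&=\int b_k(\xi_0,\ldots,\xi_{k-1})(x_{k-1},\ldots,x_{q-1})\,\prod_{i<k}d\nu_{x_i}(\xi_i).
\end{align*}
Expanding the differential gives $dg_k=c_k+(-1)^{k-1}c_{k-1}$ for $1\leq k\leq q$. Now $c_0=c$, and $c_q$ restricts to $\mathscr Pf$ on the orbit $\Gamma o$. So $f$ or $-f$ is a boundary value of the class of $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every class is represented by a closed $\Gamma$-invariant form $\omega$, which is bounded because $\Gamma\backslash X$ is compact. We have $j(\omega)\leq j(q)$ and $L\geq1$, so Theorem~\ref{thm:forms}(ii) applies.
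\end{proof}

We finish with the lower bounds used in Example~\ref{exam:product}.

\begin{prop}\label{prop:sharp}
Let $\Gamma<G$ be discrete and let $\ZZ^j\times\Lambda$ be a subgroup of $\Gamma$, with $j\geq1$. Suppose that $\alpha\in\hh^q(\Gamma,\RR)$ is non-zero on the cross product of the fundamental class of $\ZZ^j$ with a class in $\hh_{q-j}(\Lambda,\RR)$.
\begin{enumerate}[(i)]
\item No cocycle representing $\alpha$ is $o(R^j)$ on tuples of diameter at most $R$ in $\Gamma o$.
\item No boundary value of $\alpha$ is $O(L^s)$ with $s<j$.
\item If $q=j$, no boundary value of $\alpha$ is $O(L^s)$ for any $s$.
\end{enumerate}
\end{prop}

\begin{proof}
Represent the cross product by a finite cycle, and apply the endomorphism of $\ZZ^j\times\Lambda$ that multiplies $\ZZ^j$ by $m$. The resulting cycles have bounded $\ell^1$-norm and simplices of diameter $O(m)$. The value of $\alpha$ on them is a non-zero constant times $m^j$. This proves~(i).

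Let $f$ be a boundary value that is $O(L^s)$, where we may assume $s\geq0$. Suppose that the points $\gamma_io$ have diameter $R$. By~\eqref{eq:poisson}, Lemma~\ref{lem:moments} and the invariance of $L$, the set $\{L>u\}$ has measure at most $Ce^{CR-\epsilon u}$ for the product of the $\nu_{\gamma_io}$. Hence $\mathscr Pf=O((1+R)^s)$, and~(ii) follows from~(i).

For almost every $\xi$, the cocycle identity shows that
$$b(\gamma_1,\ldots,\gamma_q)=\int f(\xi,\xi_1,\ldots,\xi_q)\,d\nu_{\gamma_1o}(\xi_1)\cdots d\nu_{\gamma_qo}(\xi_q)$$
is a primitive of $\mathscr Pf$, though not an invariant one. The integral of $L(\xi,\cdot)^s$ against $\nu_x^{\otimes q}$ is finite and does not depend on $(x,\xi)$, since $G$ is transitive on $X\times B$. By~\eqref{eq:poisson}, $b$ is therefore bounded on tuples of bounded diameter. If $q=j$, triangulate a cube of side $m$ in $\ZZ^q$ by translates of finitely many fixed simplices. The value of $\mathscr Pf$ on this cube is a non-zero constant times $m^q$. It is also the value of $b$ on the boundary, which is $O(m^{q-1})$. This contradiction proves~(iii).
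\end{proof}

The proposition also shows that Corollary~\ref{cor:bounded}(ii) is optimal for every $G$. Take a parallel set of dimension $\srk X$ and write it as $\RR^j\times Y$, where $j\geq1$ and $Y$ has no Euclidean factor. The corresponding Levi subgroup contains a discrete group $\ZZ^j\times\Lambda$ acting cocompactly on it and preserving the orientation. Pull back the volume form of $\RR^j\times Y$ by the nearest point projection from $X$. The result is a bounded closed invariant form of degree $\srk X$, and its class is not bounded.

\end{document}
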